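\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Deformed roots of unity and the $3k-4$ theorem]{Deformed roots of unity and robust forms of Freiman's $3k-4$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study small sumsets by deforming the $p$-th roots of unity to the roots of a trinomial with full symmetric Galois group. For every prime $p$, we prove the $3k-4$ conjecture in $\Z/p\Z$, with the conjectured constants, when its hypothesis is imposed on $A+A+\{0,q\}$ for some $q\neq0$. For two classes of sets we prove the conjecture as stated. We deduce an inverse theorem for Tao's convolution inequality in compact connected abelian groups, at every density and with errors of optimal order. We also prove a removal-free $3k-4$ theorem for popular sums of integers, which confirms a conjecture of Shao with the optimal exponent.
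\end{abstract}

\maketitle

\section{Introduction}

This paper introduces a deformation method for inverse sumset problems at large density. Throughout, $p$ is a prime, $\Z_p=\Z/p\Z$, $\T=\mathbb R/\Z$ and $2A=A+A$. A progression always means an arithmetic progression, and $\mu$ is the Haar probability measure of the compact group at hand.

\subsection{Freiman's $3k-4$ theorem modulo a prime}

Freiman~\cite{Freiman} proved that a set $A$ of $k$ integers with $|2A|\le3k-4$ lies in a progression with at most $|2A|-k+1$ terms. In $\Z_p$ the complement of the sumset must also be large enough. Call a pair $(k,h)$ \emph{admissible} if
\[
 h<p,\qquad h\le 3k-4,\qquad 2h\le p+2k-3,
\]
and the last two inequalities are not both equalities. The $3k-4$ conjecture says that Freiman's conclusion holds for $A\subseteq\Z_p$ whenever $(|A|,|2A|)$ is admissible. This form is due to Serra and Z\'emor~\cite{SZ}, with a correction by Candela, Serra and Spiegel~\cite{CSS}.

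Known results give up much of either the doubling range or the density range. Green and Ruzsa~\cite{GR} reach $3k-4$ for extremely sparse sets, and Lev and Shkredov~\cite{LSh} reach doubling $2.59$ at density $0.0045$. Under the conjectured density condition, Serra and Z\'emor reach doubling $2.0001$ and Grynkiewicz~\cite{G24} reaches $2.01$. Our first theorem keeps both ranges and enlarges the sumset by one translate.

\begin{theorem}\label{thm:main}
Let $A\subseteq\Z_p$ be nonempty and let $q\in\Z_p\setminus\{0\}$. If the pair $\bigl(|A|,\,|A+A+\{0,q\}|\bigr)$ is admissible, then $A$ lies in a progression with at most $|2A|-|A|+1$ terms.
\end{theorem}

The added translate costs the number of maximal progressions of difference $q$ in $2A$. We do not know how to remove this cost in general, so the conjecture itself remains open. It can be removed in two cases.

\begin{theorem}\label{thm:exact}
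Let $A\subseteq\Z_p$ be nonempty with $(|A|,|2A|)$ admissible. Suppose that either
\begin{enumerate}
\item there are progressions $P\supseteq A$ and $Q\subseteq 2A$ with the same difference and $|Q|\ge 2|P|-p$, or
\item $A$ is a union of fewer than $\log_4p$ progressions with the same difference.
\end{enumerate}
Then $A$ lies in a progression with at most $|2A|-|A|+1$ terms.
\end{theorem}

\subsection{Popular sumsets and Tao's convolution inequality}

Let $G$ be a compact connected abelian group and $A\subseteq G$ a compact set of measure $\alpha$. Building on Bilu~\cite{Bilu}, Jing and Meng~\cite{JM} proved the $3k-4$ theorem in $G$ for sufficiently small $\alpha$, and they expected it to hold for $\alpha<1/4$. In a connected group the extra translate in Theorem~\ref{thm:main} costs nothing. This gives their conclusion whenever $\alpha\le1/2$ and $\mu(2A)<\min\{3\alpha,\frac12+\alpha\}$ (Proposition~\ref{prop:compact}). Candela and de Roton~\cite{CdR} had obtained this in $\T$ for doubling at most $2.0001$.

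Our second aim is a robust version. For $t>0$ put
\[
 \sigma_t(A)=\frac1t\int_G\min\{1_A*1_A,\,t\}\,d\mu .
\]
Tao~\cite{Tao} showed that $\sigma_t(A)\ge\min\{2\alpha-t,1\}$ for $t\le\alpha$. Near equality was studied in~\cite{Tao} and by Christ and Iliopoulou~\cite{CI}. Jing and Meng~\cite[Theorem 1.4]{JM} treat $\sigma_t(A)\le(3-\kappa)\alpha$ for small $\alpha$, with errors that tend to zero with $t$ at the rate given by a removal lemma. We obtain errors linear in $t$.

\begin{theorem}\label{thm:tao}
There are an absolute constant $\eta>0$ and constants $C_\kappa$, for $\kappa>0$, with the following property. Let $G$ be a compact connected abelian group, let $A\subseteq G$ be compact of measure $\alpha\le1/2$, and let $t>0$. Suppose that either
\begin{itemize}
\item[(a)] $\sigma_t(A)\le\min\{3\alpha,\frac12+\alpha\}-\kappa$, and $C=C_\kappa$; or
\item[(b)] $\alpha\le\eta$ and $\sigma_t(A)\le3\alpha-Ct$, where $C=200$.
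\end{itemize}
Then there are a continuous surjective homomorphism $\chi:G\to\T$ and a compact arc $I$ with
\[
 \mu\bigl(A\setminus\chi^{-1}(I)\bigr)\le Ct,\qquad \mu(I)\le\sigma_t(A)-\alpha+Ct .
\]
\end{theorem}

The order $t$ is best possible. An arc together with a distant arc of length $t/4$ has $\sigma_t\approx\frac52\alpha$, so an exceptional set of order $t$ is needed. Two arcs of length $\alpha/2$ in general position have $\sigma_t=3\alpha-\frac52t$, so the loss in (b) is needed as well.

The linear errors come from the following theorem on integers.

\begin{theorem}\label{thm:Z}
Let $A,B\subseteq\Z$ have $N$ elements each, let $t\ge1$, and put $\sigma=\frac1t\sum_x\min\{1_A*1_B(x),t\}$. If $\sigma\le3N-41t$, then there are progressions $P,Q$ with the same difference and at most $\sigma-N+22t$ terms such that $|A\setminus P|\le10t$ and $|B\setminus Q|\le10t$.
\end{theorem}

Suppose that all but $\delta N^2$ of the sums $a+b$ lie in a set $S$ with $|S|\le(3-\varepsilon)N-4$. Shao~\cite{Shao} used the removal lemma to prove Freiman's conclusion up to errors $\varepsilon N$, for $\delta$ small in terms of $\varepsilon$. He conjectured that $\delta$ can be polynomial in $\varepsilon$, and noted that $\delta=c\varepsilon^2$ would be optimal. Shao and Xu~\cite{SX} had proved the quadratic bound with $(3+\sqrt5)/2$ in place of $3$. Taking $t=\sqrt\delta N$, so that $\sigma\le|S|+t$, Theorem~\ref{thm:Z} gives the conjecture with $\delta=(\varepsilon/42)^2$. (If $t<1$, no sum is missing and the classical theorem applies.)

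\subsection{The deformation argument}

Let $U$ be the span of the monomials $z^a$, $a\in A$, viewed as functions on the $p$-th roots of unity. The span $U^2$ of all products has dimension $|2A|$. Thus the roots of unity become $p$ points in a projective space which impose only $|2A|$ conditions on quadrics. A nonconstant Freiman homomorphism $A\to\C$ is the same as a common tangent direction to these quadrics at one of the points. Such directions are predicted by the Eisenbud--Harris conjecture in Castelnuovo theory~\cite{Harris,Petrakiev}. For other linear analogues of inverse sumset theorems, see~\cite{BSZ,CZ}.

In Section~\ref{sec:quadrics} we find a tangent direction when a Galois group permutes the points arbitrarily. This is a form of the symmetric position used by Petrakiev~\cite{Petrakiev}. The argument borrows from Petri's analysis of canonical curves and from Petridis's proof of Pl\"unnecke's inequality~\cite{Petridis}.

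The roots of unity do not have this much symmetry, so we replace $z^p-1$ by $z^p+cz^j-1$. The dimension of $U^2$ may grow under this deformation. For $j=1$ it stays at most $|A+A+\{0,1\}|$, and in the cases of Theorem~\ref{thm:exact} we can arrange that it does not grow. We then let $c\to0$.

\subsection*{Organization}
Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:quadrics} contains the linear algebra, and Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:exact}. Section~\ref{sec:compact} passes to connected groups. Theorems~\ref{thm:tao} and~\ref{thm:Z} are proved in Section~\ref{sec:popular}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Additive combinatorics}

Besides the Cauchy--Davenport theorem and Freiman's theorem above, we use the following results.

\begin{fact}[Kneser; Freiman's lemma, see~\cite{TV}]\label{fact:classical}
If $A,B$ are finite nonempty subsets of an abelian group and $H$ is the stabilizer of $A+B$, then $|A+B|\ge|A+H|+|B+H|-|H|$. If a finite set $A\subseteq\Z^2$ is not contained in a line, then $|2A|\ge3|A|-3$.
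\end{fact}

\begin{fact}[Grynkiewicz~\cite{G10}]\label{fact:pollard}
Let $\tau\ge1$ be an integer and let $A,B$ be finite subsets of an abelian group with $|A|,|B|\ge\tau$. Then either
\[
 \sum_x\min\{1_A*1_B(x),\tau\}\ge\tau|A|+\tau|B|-2\tau^2+1,
\]
or there are $A'\subseteq A$ and $B'\subseteq B$ with $|A\setminus A'|+|B\setminus B'|<\tau$ and $A'+B'=\{x:1_A*1_B(x)\ge\tau\}$.
\end{fact}

\begin{fact}[Green--Ruzsa~\cite{GR}]\label{fact:GR}
There is $\eta_0>0$ such that, for large $p$, every $A\subseteq\Z_p$ with $|A|\le\eta_0p$ and $|A-A|\le40|A|$ lies in a progression with at most $p/3$ terms.
\end{fact}

\subsection{Compact groups}

The next fact is the removal lemma of Candela, Szegedy and Vena~\cite{CSV}, in the form of~\cite[Lemma 6.2]{JM}.

\begin{fact}\label{fact:removal}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds in every compact abelian group $G$. If $A$ is compact, $S$ is Borel and $\int_{G\setminus S}1_A*1_A\,d\mu\le\delta$, then there is a compact $A'\subseteq A$ with $\mu(A\setminus A')\le\varepsilon$ and $\mu(2A'\setminus S)\le\varepsilon$.
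\end{fact}

Call a finite union of open boxes in a torus \emph{elementary}. A compact connected abelian group $G$ has torus quotients with arbitrarily small kernels. Hence, given a compact $A\subseteq G$ and a neighbourhood $V$ of $0$, there are a quotient $\pi:G\to\T^n$ and an elementary set $B$ with
\[
 A\subseteq\pi^{-1}(B)\subseteq A+V .
\]
We call $B$ an \emph{elementary approximation} of $A$. By outer regularity, the measures of $B$, $2B$ and $B-B$ tend to those of $A$, $2A$ and $A-A$ as $V$ shrinks.

\section{Quadrics through points in symmetric position}\label{sec:quadrics}

In this section $\Gamma$ is a set of $p$ points and $L$ is a field on which $\Sym(\Gamma)$ acts by automorphisms. The group acts semilinearly on $L^\Gamma$ by $(\gamma f)(\gamma T)=\gamma(f(T))$. For $D\subseteq\Gamma$, we regard $\Sym(D)$ as the subgroup fixing every point outside $D$.

For subspaces $X,Y\subseteq L^\Gamma$, let $XY$ be the span of the products $xy$, and let $X|_D$ be the space of restrictions to $D$. Let $X(-D)$ be the subspace of functions vanishing on $D$. Orthogonality refers to the form $\sum_Tx(T)y(T)$.

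We use the following observation throughout. If $X$ is $\Sym(D)$-stable and $m=\dim X|_D$, then evaluation at \emph{any} $m$ points of $D$ is an isomorphism $X|_D\to L^m$. Indeed, this holds for some $m$ points, and hence for all by symmetry. We refer to this as \emph{general position}.

\begin{proposition}\label{prop:tangent}
Let $U\subseteq L^\Gamma$ be a nonzero $\Sym(\Gamma)$-stable subspace such that $(\dim U,\dim U^2)$ is admissible. Then $U(-R)^2\ne U^2(-R)$ for some $R\in\Gamma$.
\end{proposition}

The proof rests on an inductive lemma. Let $D\subseteq\Gamma$ and let $X,Y\subseteq L^\Gamma$ be $\Sym(D)$-stable. Let $b_{PQ}=b_{QP}$, for $P,Q\in D$, be bilinear forms on $X\times Y$ satisfying
\[
 \gamma(b_{PQ}(x,y))=b_{\gamma P,\gamma Q}(\gamma x,\gamma y)\qquad(\gamma\in\Sym(D)).
\]
The \emph{rank} of $(D,X,Y)$ is the rank of the pairing
\begin{equation}\label{eq:pairing}
 \bigoplus_{P\in D}X(-P)\times\bigoplus_{Q\in D}Y(-Q)\to L,\qquad
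 \bigl((x_P),(y_Q)\bigr)\mapsto\sum_{P,Q}b_{PQ}(x_P,y_Q).
\end{equation}
Its kernels on single summands are
\begin{align*}
 X_P&=\{x\in X(-P): b_{PQ}(x,Y(-Q))=0\text{ for all }Q\in D\},\\
 Y_P&=\{y\in Y(-P): b_{QP}(X(-Q),y)=0\text{ for all }Q\in D\}.
\end{align*}

\begin{lemma}\label{lem:induction}
Let $\rho$ be the rank of $(D,X,Y)$, and suppose that
\[
 |D|\ge\rho+3,\qquad \dim X|_D+\dim Y|_D\ge|D|+\rho+2 .
\]
\begin{enumerate}
\item Let $P\ne Q$ and $x(Q)y(Q)=0$. If $(x,y)$ lies in $X_P\times Y$ or in $X\times Y_P$, then $b_{PQ}(x,y)=0$.
\item There are $R\in D$, $x\in X$ and $y\in Y$ such that $xy|_D$ is the indicator function of $R$, and $b_{PQ}(x,y)=0$ for all distinct $P,Q\in D\setminus\{R\}$. Moreover $x\in X_P$ or $y\in Y_P$ for some $P\ne R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=\dim X|_D$ and $n=\dim Y|_D$. Both are at least $\rho+2$. Put
\[
 \Delta=\dim X(-P)/X_P,\qquad \Delta'=\dim Y(-P)/Y_P .
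\]
These numbers are at most $\rho$, and by symmetry they do not depend on $P$. Hence
\[
 \dim X_P|_D\ge m-1-\Delta\ge1,\qquad \dim Y_P|_D\ge n-1-\Delta'\ge1 .
\]
The spaces $X_P$ and $Y_P$ are stable under $\Sym(D\setminus\{P\})$, so neither vanishes identically at any $Q\in D\setminus\{P\}$.

(1) Say $x\in X_P$. If $y(Q)=0$, the claim is the definition of $X_P$. If $x(Q)=0$, write $y=y_0+y_1$ with $y_0\in Y(-Q)$ and $y_1\in Y_P$. Then $b_{PQ}(x,y_0)=0$ as before, and $b_{PQ}(x,y_1)=b_{QP}(x,y_1)=0$ by the definition of $Y_P$.

(2) We use induction on $\rho$. Suppose $\rho=0$, so that $X_P=X(-P)$ and $Y_P=Y(-P)$. Fix $R$ and split $D\setminus\{R\}$ into two sets, of sizes at most $m-1$ and $n-1$. By general position there are $x$ vanishing on the first set and $y$ vanishing on the second, with $x(R)=y(R)=1$. Part (1) gives the conclusion.

Now suppose $\rho>0$, so that $\Delta,\Delta'\ge1$. Fix $P$, put $D_1=D\setminus\{P\}$, and consider the two triples
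\[
 (D_1,X_P,Y)\qquad\text{and}\qquad(D_1,X,Y_P).
\]
By (1), the space $\bigoplus_{Q\in D_1}X_P(-Q)$ is orthogonal under \eqref{eq:pairing} to the summand $Y(-P)$. Modulo the right kernel, that summand has dimension $\Delta'$. So the first triple has rank at most $\rho-\Delta'$. Likewise the second has rank at most $\rho-\Delta$. Both therefore satisfy the first hypothesis of the lemma.

Let $\Lambda=m+n-|D|-\rho\ge2$, and let $\Lambda_1,\Lambda_2$ be the corresponding quantities for the two triples. General position gives $\dim Y|_{D_1}=\min\{n,|D|-1\}$, and similarly for $X$. Thus
\[
 \Lambda_1\ge\Lambda+\Delta'-\Delta-1_{\{n=|D|\}},\qquad
 \Lambda_2\ge\Lambda+\Delta-\Delta'-1_{\{m=|D|\}} .
\]
If $m=n=|D|$, then $\Lambda=|D|-\rho\ge3$. So in every case $\Lambda_1+\Lambda_2\ge3$, and one of the triples also satisfies the second hypothesis.

Apply the induction hypothesis to that triple. The resulting pair has $x\in X_P$ or $y\in Y_P$. Hence $x(P)y(P)=0$, and (1) gives $b_{PQ}(x,y)=0$ for all $Q\in D_1\setminus\{R\}$.
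\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
Let $k=\dim U$, and write $\dim U^2=2k-1+g$. By general position, some nonzero product of two elements of $U$ has $\min\{2k-2,p-1\}$ zeros. Since $U^2$ is in general position and $\dim U^2<p$, it follows that $g\ge0$.

Let $W=(U^2)^\perp$ and $\nu=\dim W$, so that $p=2k-1+g+\nu$. Admissibility says that $k\ge g+3$ and $\nu\ge g+2$, not both with equality. We cannot have $k=\nu=g+3$, since then $p=4g+8$. So one of the two cases below occurs.

In each case we choose sets $D\subseteq Z\subseteq\Gamma$, a function $w$ whose zero set is exactly $Z$, and functions $u_P\in U$ with $u_P(Q)=1_{\{P=Q\}}$ for $P,Q\in D$. We then put
\[
 b_{PQ}(x,y)=\sum_{T\notin Z}\frac{u_Pu_Qxy}{w}(T).
\]
Given $R,x,y$ as in Lemma~\ref{lem:induction}(2), we define a linear functional on $U^2$ by
\[
 \Psi(f)=\sum_{T\notin Z}\frac{fxy}{w}(T)-\sum_{P\in D\setminus\{R\}}b_{PP}(x,y)f(P).
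\]
Then $\Psi(u_Pu_Q)=0$ for all $P,Q\in D\setminus\{R\}$. We will show that $\Psi$ vanishes on $U(-R)^2$ but not on $U^2(-R)$.

\medskip
\emph{Case 1: $k\ge g+4$ and $\nu\ge g+2$.} Take $Z=D$ of size $k-1$ and a point $O\notin D$. Let $(u_P)_{P\in D},w$ be the basis of $U$ dual to the points of $D\cup\{O\}$. Take $X=U$ and $Y=W$.

The pairing \eqref{eq:pairing} equals $\sum_{T\notin Z}(\phi\psi/w)(T)$, where $\phi=\sum u_Px_P$ and $\psi=\sum u_Qy_Q$ both vanish on $Z$. Here $\phi$ lies in $U^2(-D)$, which has dimension $k+g$. This space contains $wU$, which has dimension $k$ because $p-|Z|\ge k$. If $\phi=wu$, the pairing equals $\sum_{T\in\Gamma}(u\psi)(T)$, and this is zero since $U^2\perp W$. Therefore $\rho\le g$.

We have $|D|\ge g+3$, $\dim X|_D=|D|$ and $\dim Y|_D=\min\{\nu,k-1\}\ge g+2$. So Lemma~\ref{lem:induction} applies. For $u\in U$ we have $ux\perp y$, and hence
\[
 \Psi(wu)=-\sum_{T\in D}(uxy)(T)=-u(R).
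\]
The space $U(-R)$ is spanned by $w$ and the $u_P$ with $P\ne R$. Thus $\Psi$ vanishes on $U(-R)^2$, while $\Psi(wu_R)=-1$ and $wu_R\in U^2(-R)$.

\medskip
\emph{Case 2: $k=g+3$ and $\nu\ge k+1$.} Take disjoint sets $D,D'$ of sizes $k$ and $\nu-k-1$, put $Z=D\cup D'$, and fix $O\notin Z$. Let $(u_P)$ be the basis of $U$ dual to $D$, and let $w\in W(-Z)$ satisfy $w(O)=1$. Take $X=Y=W(-D')$. This space has dimension $k+1$ and restricts onto $L^D$.

Regard $UY$ as a space of functions on $\Gamma\setminus D'$, which has $3k+g$ points. Let $V$ be its orthogonal complement there. Then $V$ contains the restriction of $U$, so $\dim V=k+e$ for some $e\ge0$. The space $(UY)(-D)$ has dimension $k+g-e$. It contains the $k$-dimensional space $wU$, which pairs to zero as in Case 1. Hence $\rho\le g-e$, and Lemma~\ref{lem:induction} applies.

The functional $\Psi$ vanishes on $U(-R)^2$. By symmetry between $X$ and $Y$, we may assume $x\in X_P$ with $P\ne R$. It remains to show that $\Psi(u_Pu_R)=b_{PR}(x,y)$ is nonzero.

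By Lemma~\ref{lem:induction}(1), for each $Q\ne P$ there is a scalar $\theta_Q$ with
\[
 b_{PQ}(x',y')=\theta_Q\,x'(Q)y'(Q)\qquad\text{on }X_P\times Y .
\]
Suppose $b_{PR}(x,y)=0$. Then $\theta_R=0$, and by symmetry every $\theta_Q$ is zero. For $x'\in X_P$, the functional $b_{PP}(x',\cdot)$ is a multiple of evaluation at $P$. So the function $u_Px'/w$ on $\Gamma\setminus Z$ extends uniquely to an element of $V$ vanishing on $D\setminus\{P\}$.

This defines a linear map from $X_P$ to a space of dimension $e+1$, by general position of $V$. The map is injective, because $u_P$ has no zeros outside $D$ and a nonzero element of $X$ has at most $k$ zeros outside $D'$. But $\dim X_P\ge k-\rho\ge e+3$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:exact}}\label{sec:proof}

We first show that a nonconstant Freiman homomorphism is enough. The proof is that of Lev and Smeliansky~\cite{LS}, carried out in a group with torsion.

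\begin{lemma}\label{lem:cylinder}
Let $F\subseteq\Z\times\Z_p$ have $k$ elements, not all with the same first coordinate. If $|2F|\le\min\{3k-4,\,p-1\}$, then $F$ lies in a progression with at most $|2F|-k+1$ terms.
\end{lemma}

\begin{proof}
Let $k_i$ be the size of the fibre of $F$ over $i\in\Z$, and put $F^*=\{(i,j):0\le j<k_i\}\subseteq\Z^2$. Since $|2F|<p$, the Cauchy--Davenport theorem gives $|2F^*|\le|2F|$. By Fact~\ref{fact:classical}, $F^*$ lies in a line, so every $k_i$ is at most $1$.

Translate $F$ so that $0$ is its element with the least first coordinate, and let $e$ be the element with the greatest. Let $\bar F$ be the image of $F$ in the finite group $(\Z\times\Z_p)/\langle e\rangle$. Then $|\bar F|=k-1$. The set $F\cup(F+e)\subseteq2F$ has $2k-1$ elements and maps onto $\bar F$. Hence $|2F|\ge|2\bar F|+k$, and these $k$ extra elements lie over $\bar F$.

Let $H$ be the stabilizer of $2\bar F$. As $|H|<p$, the preimage $\tilde H$ of $H$ meets $\{0\}\times\Z_p$ trivially, so it is infinite cyclic. If $\bar F\subseteq H$, then $F$ lies in the progression in $\tilde H$ from $0$ to $e$. This has $|H|+1\le|2F|-k+1$ terms, as required.

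Otherwise put $\delta=|\bar F+H|-|\bar F|$. Kneser's theorem gives
\[
 |2\bar F|\ge2(k-1+\delta)-|H|>|\bar F+H| .
\]
So some coset of $H$ inside $2\bar F$ misses $\bar F$. It is the sum of two cosets that meet $\bar F$, each in at least $|H|-\delta$ points. Since $\tilde H\cong\Z$, at least $2(|H|-\delta)-1$ elements of $2F$ lie over it. Therefore
\[
 |2F|\ge|2\bar F|+k+(|H|-2\delta-1)\ge3k-3,
\]
a contradiction.
\end{proof}

We now set up the deformation. Fix $0<j<p$ and an indeterminate $c$. Let $\Gamma\subseteq\C[[c]]$ be the set of roots of
\[
 z^p+cz^j-1,
\]
and let $L=\C(c,\Gamma)$. The Galois group of $L/\C(c)$ is the monodromy group of the rational function $z^{-j}-z^{p-j}$. Its critical points over finite values are the $p$ solutions of $z^p=-j/(p-j)$. They are simple, and their critical values $\frac p{p-j}z^{-j}$ are distinct. The group is therefore transitive and generated by transpositions, so it is $\Sym(\Gamma)$.

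Let $\tilde A\subseteq\Z$ be a set of representatives for $A\subseteq\Z_p$. We view the monomials $z^s$ as elements of $L^\Gamma$; they are fixed by $\Sym(\Gamma)$. Let $\mathcal O$ be the localization of $\C[c]$ at $c=0$, and let $M$ be the $\mathcal O$-module generated by the $z^s$ with $s\in2\tilde A$. Call $s,s'\in2\tilde A$ \emph{linked} if $s\equiv s'\pmod p$ and $z^s-z^{s'}\in cM$. This is an equivalence relation.

\begin{proposition}\label{prop:linked}
Suppose that $2\tilde A$ has at most $h$ classes of linked elements, where $(|A|,h)$ is admissible. Then $A$ lies in a progression with at most $|2A|-|A|+1$ terms.
\end{proposition}

\begin{proof}
Let $k=|A|$ and let $U$ be the $L$-span of the $z^a$, $a\in\tilde A$. These monomials are independent modulo $c$, so $\dim U=k$. By Nakayama's lemma, $M$ is generated by one monomial from each class, so $\dim U^2\le h$. Proposition~\ref{prop:tangent} gives $R\in\Gamma$ and a functional $\Psi$ on $U^2$ which vanishes on $U(-R)^2$ and is not a multiple of evaluation at $R$.

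Fix $a_0\in\tilde A$. After subtracting a multiple of that evaluation, we may assume $\Psi(z^{2a_0})=0$. Put $\lambda(a)=R^{-a-a_0}\Psi(z^{a+a_0})$. Applying $\Psi$ to products of the functions $(z/R)^a-(z/R)^{a_0}\in U(-R)$, we get
\[
 \Psi(z^{a+b})=R^{a+b}\bigl(\lambda(a)+\lambda(b)\bigr)\qquad(a,b\in\tilde A).
\]
In particular $\lambda\ne0$, while $\lambda(a_0)=0$.

Multiply $\Psi$ by a power of $c$ so that $\lambda$ takes values in $\C[[c]]$ and its reduction $\lambda_0$ modulo $c$ is nonzero. Then $\Psi(M)\subseteq\C[[c]]$. Since $R^p\equiv1\pmod c$, the value $\lambda_0(a)+\lambda_0(b)$ depends only on the class of $a+b$. After composing with a suitable $\mathbb Q$-linear map $\C\to\mathbb Q$, we may assume that $\lambda_0$ is integer valued and still nonconstant.

The set $F=\{(\lambda_0(a),a\bmod p):a\in\tilde A\}$ now has $|2F|\le h$. By Lemma~\ref{lem:cylinder}, $A$ lies in a progression with at most $h-k+1<p/2$ terms. So $A$ is the image of a set of integers with sumset of the same size under an affine map, and Freiman's theorem finishes the proof.
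\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Dilate and translate $A$ so that $q=1$ and $-1\notin2A$. Take $\tilde A\subseteq[0,p-1]$ and $j=1$, so that
\begin{equation}\label{eq:relation}
 z^m=z^{m+p}+cz^{m+1}\qquad(m\in\Z).
\end{equation}
Each residue has at most two representatives in $2\tilde A$. Suppose that $s$ and $s+p$ both lie in $2\tilde A$. Let $s'$ be the least integer greater than $s$ which lies in $2\tilde A$ or has residue outside $2A$. Then $s'\le p-1$, and $m+p\in2\tilde A$ for all $s<m<s'$.

If $s'\in2\tilde A$, descending induction with \eqref{eq:relation} gives $z^{s+1}\in M$. Hence $s$ and $s+p$ are linked. Otherwise the residue of $s'$ lies in $(2A+1)\setminus2A$, and $s$ is determined by $s'$, as the largest element of $2\tilde A$ below it. So the number of classes is at most
\[
 |2A|+|(2A+1)\setminus2A|=|A+A+\{0,1\}|,
\]
and Proposition~\ref{prop:linked} applies.
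\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By Proposition~\ref{prop:linked}, it is enough to choose $\tilde A$ and $j$ so that congruent elements of $2\tilde A$ are linked.

(1) We may assume that $\tilde A\subseteq[0,\ell]$, where $\ell=|P|-1$, and that $m=2\ell-p\ge0$. Since $|Q|\ge m+2$, there is $0<j<p$ such that every integer in $[j,j+m]$ has residue in $2A$. Let $M'$ be generated by $M$ and the $z^s$ with $s\in[j,j+m]$.

Two distinct congruent integers in $[0,2\ell]$ have the form $s,s+p$ with $s\in[0,m]$. For these, $z^s-z^{s+p}=cz^{s+j}\in cM'$. Every element of $[j,j+m]\subseteq[0,2\ell]$ is congruent to an element of $2\tilde A$, so $M'=M+cM'$. By Nakayama's lemma $M'=M$, and the claim follows.

(2) Split $A$ into $d<\log_4p$ maximal progressions. By the pigeonhole principle, we can dilate $A$ so that their last terms have representatives $e_i$ with $|e_i|<p/4$. Let $j\in(0,p)$ be the new common difference, and let $\tilde A$ be the union of the corresponding integer progressions $\{e_i-mj:0\le m\le n_i\}$.

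The last term of a maximal progression in $2A$ is a sum of two last terms. So that progression can be represented as $\{e-mj:0\le m\le n\}$ with $|e|<p/2$. Let $M'$ be generated by the $|2A|$ monomials $z^{e-mj}$ obtained in this way.

Consider $s=e_i+e_{i'}-m'j\in2\tilde A$, and let $e$ be the last term of the maximal progression containing its residue. Write $e_i+e_{i'}=e-mj+lp$, where $0\le m\le m+m'\le n$. Since $|lp-mj|<p$, we have $0\le l\le m$. From $z^{p-j}=z^{-j}-c$ we get
\[
 z^s=z^{e-(m+m'-l)j}(z^{-j}-c)^l\in z^{e-(m+m')j}+cM' .
\]
Thus $M\subseteq M'$ and $M'=M+cM'$. Again $M'=M$, and the claim follows.
\end{proof}

\section{Compact connected groups}\label{sec:compact}

For a large prime $p$, let $N=\lfloor p^{1/(n+1)}\rfloor$ and define
\[
 \phi_p:\Z_p\to\T^n,\qquad \phi_p(x)=\tfrac xp\,(1,N,\dots,N^{n-1}).
\]
Each fixed nontrivial character of $\T^n$ is nontrivial on the image once $p$ is large. So the images become equidistributed, and also $\phi_p(1)\to0$. For an elementary set $B$ we write $B_p=\phi_p^{-1}(B)$.

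\begin{lemma}\label{lem:transfer}
Let $B\subseteq\T^n$ be elementary. Let $\ell<1/2$ and $\theta\ge0$ satisfy $(\mu(B)-\theta)\cos\pi\ell>\theta$. Suppose that, for all large $p$, all but at most $\theta p$ elements of $B_p$ lie in a progression with at most $\ell p$ terms. Then $\mu(B\setminus\chi^{-1}(I))\le\theta$ for some nontrivial character $\chi:\T^n\to\T$ and compact arc $I$ of length $\ell$. If $\theta=0$, then $B\subseteq\chi^{-1}(I)$.
\end{lemma}

\begin{proof}
Some nontrivial character $\xi_p$ of $\Z_p$ maps the progression into an arc $I_p$ of length $\ell$. By hypothesis, the normalized Fourier coefficient of $1_{B_p}$ at $\xi_p$ stays bounded away from zero.

Let $f$ be a trigonometric polynomial close enough to $1_B$ in $L^1$. By equidistribution, $f\circ\phi_p$ also has a nonzero coefficient at $\xi_p$ for large $p$. So $\xi_p=\chi\circ\phi_p$ for one of the finitely many frequencies $\chi$ of $f$. Pass to a subsequence along which $\chi$ is fixed and $I_p\to I$, and use equidistribution again. The last statement holds because $B\setminus\chi^{-1}(I)$ is open.
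\end{proof}

\begin{proposition}\label{prop:compact}
Let $G$ be a compact connected abelian group. Let $A\subseteq G$ be compact of measure $\alpha\le1/2$, with $\mu(2A)<\min\{3\alpha,\frac12+\alpha\}$. Then some nontrivial character maps $A$ into a compact arc of length $\mu(2A)-\alpha$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$ be small, and let $B$ be an elementary approximation of $A$ with $\mu(2B)<\mu(2A)+\varepsilon$. Since $\phi_p(1)\to0$, for large $p$ we have
\[
 |B_p|\ge(\alpha-\varepsilon)p,\qquad |B_p+B_p+\{0,1\}|\le(\mu(2A)+\varepsilon)p .
\]
This pair is admissible. Theorem~\ref{thm:main} and Lemma~\ref{lem:transfer} give a nontrivial character of $G$ which maps $A$ into an arc of length $\mu(2A)-\alpha+3\varepsilon<1/2$.

The Fourier coefficient of $1_A$ at this character is bounded below uniformly in $\varepsilon$. By Parseval's identity only finitely many characters occur, and we let $\varepsilon\to0$.
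\end{proof}

\section{Popular sumsets}\label{sec:popular}

We begin with the integers. As in~\cite{SX}, we follow Lev and Smeliansky. The additional input is Fact~\ref{fact:pollard}, applied after reducing modulo the diameter.

\begin{lemma}\label{lem:robust}
Let $A,B,S\subseteq\Z$ be finite, with $A,B\subseteq[0,\ell]$, $\{0,\ell\}\subseteq A$, $0\in B$ and $\gcd(A\cup B)=1$. Call a pair $(a,b)\in A\times B$ bad if $a+b\notin S$. Suppose there are at most $E$ bad pairs, and each $a\in A$ and each $b\in B$ lies in at most $K$ of them. Then, with $n=\min\{|A|,|B|\}$,
\[
 |S|\ge\min\{\ell+n,\,3n\}-5K-3\sqrt E-6 .
\]
\end{lemma}

\begin{proof}
Put $\tau=\lfloor\sqrt E\rfloor+1$. We prove the bound with error $5K+3\tau+3$, so we may assume $n>\tau$. For nonempty $A_1\subseteq A$ and $B_1\subseteq B$, the sums in $\min A_1+B_1$ and $A_1+\max B_1$ show that
\begin{equation}\label{eq:chain}
 |S\cap(A_1+B_1)|\ge|A_1|+|B_1|-1-2K .
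\end{equation}

Let bars denote images in $\Z/\ell\Z$, so that $|\bar A|,|\bar B|\ge n-1$. For all but at most $2K$ elements $b\in B$, both $b$ and $b+\ell$ lie in $S$. So at least $n-1-2K$ residues in $\bar B$ have two preimages in $S$. In particular
\begin{equation}\label{eq:double}
 |S|\ge|\bar S|+n-1-2K .
\end{equation}
Let $T=\{x:1_{\bar A}*1_{\bar B}(x)\ge\tau\}$. Since $E<\tau^2$, we have
\[
 |T\setminus\bar S|<\tau,\qquad \sum_x\min\{1_{\bar A}*1_{\bar B}(x),\tau\}<\tau|\bar S|+\tau^2 .
\]

Apply Fact~\ref{fact:pollard} to $\bar A,\bar B$. In the first alternative $|\bar S|\ge2n-2-3\tau$, and \eqref{eq:double} finishes the proof. So suppose $T=A'+B'$ as in the second alternative, and let $H$ be the stabilizer of $T$. If $H$ is the whole group, then $|\bar S|>\ell-\tau$, and \eqref{eq:double} again suffices. Two cases remain.

Suppose first that $T\not\subseteq B'+H$. Choose a coset $H_1+H_2\subseteq T$ which misses $B'$, where the coset $H_1$ meets $A'$ and the coset $H_2$ meets $B'$. Put $\delta=|A'+H|+|B'+H|-|A'|-|B'|$. By \eqref{eq:chain}, at least $2|H|-\delta-1-2K$ elements of $S$ lie over $H_1+H_2$.

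That coset contains fewer than $\tau$ elements of $\bar B$. So the number of elements of $S$ over the other cosets is at least
\[
 (|T|-|H|-\tau)+(n-1-2K-\tau).
\]
Kneser's theorem gives $|T|\ge2n-1-\tau+\delta-|H|$. Adding up, we get $|S|\ge3n-4K-3\tau-3$.

Suppose now that $T\subseteq B'+H$. Then $T=B'+H$, so $A'+T=T$ and $A'\subseteq H$. Write $H=m\Z/\ell\Z$ with $m>1$. The set $A_0=A\cap m\Z$ has more than $n-\tau$ elements.

If $B$ meets two residue classes modulo $m$, apply \eqref{eq:chain} to $A_0$ and each of these two classes, and add $0$ to the rest of $B$. This gives $|S|\ge2|A_0|+|B|-2-5K$. Otherwise $B\subseteq m\Z$, and there is some $a\in A\setminus m\Z$. Then $A_0+B$ and $a+B$ are disjoint, so $|S|\ge|A_0|+2|B|-1-3K$. Both bounds suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Let $S=\{x:1_A*1_B(x)\ge t\}$ and let $E$ be the number of bad pairs, so that $\sigma=|S|+E/t$. Delete from $A$ and $B$ the elements which lie in more than $K=E/(10t)$ bad pairs. At most $10t$ elements are deleted from each set.

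After translating, dividing by a common factor and possibly exchanging the two sets, we can apply Lemma~\ref{lem:robust} with $n\ge N-10t$. Since $3\sqrt E\le E/(2t)+9t/2$ and $t\ge1$, it gives
\[
 \sigma\ge\min\{\ell+n,\,3n\}-\tfrac{21}2t .
\]
As $\sigma\le3N-41t<3n-\frac{21}2t$, the minimum is $\ell+n$. Hence $\ell+1\le\sigma-N+22t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tao}]
In case (a) we have $\alpha\ge\kappa/3$. By enlarging $C_\kappa$, we may assume that $t$ is small in terms of $\kappa$. In case (b) we have $t\le3\alpha/200$.

Let $S=\{x:1_A*1_A(x)\ge t\}$ and $E=\int_{G\setminus S}1_A*1_A\,d\mu$. Then $E\le t$ and $\sigma_t(A)=\mu(S)+E/t$. For a constant $m$ chosen below, put
\[
 A_1=\{x\in A:\mu((x+A)\setminus S)\le E/(mt)\}.
\]
This set is compact, and Markov's inequality gives $\alpha_1=\mu(A_1)\ge\alpha-mt$. We claim that some character maps $A_1$ into an arc of length less than $1/2$.

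In case (b) take $m=12$, so that $E/(mt)\le\alpha/4$ and $\alpha_1\ge\alpha/2$. For $x,y\in A_1$, the identity $x-y=(x+a)-(y+a)$ gives $1_S*1_{-S}(x-y)\ge\alpha/2$. Hence
\[
 \mu(A_1-A_1)\le2\mu(S)^2/\alpha\le36\alpha_1 .
\]
Take $\eta=\min\{\eta_0/2,1/6\}$. The claim follows from Fact~\ref{fact:GR} and Lemma~\ref{lem:transfer}, applied to an elementary approximation of $A_1$.

In case (a), let $A'$ be given by Fact~\ref{fact:removal} with $\varepsilon=\kappa/6$. Call a character a \emph{candidate} if it maps $A'$ into an arc of length $(1-\kappa)/2$. By Parseval's identity there are at most $m/3$ candidates, for some $m$ depending only on $\kappa$.

Suppose the claim fails. By Carath\'eodory's theorem, for each candidate we can choose three points of $A_1$ whose images lie in no arc of length less than $1/2$. Let $F$ be the set of all chosen points, so that $|F|\le m$. Then
\[
 \mu\bigl(2(A'\cup F)\bigr)\le\mu(S)+\frac\kappa6+|F|\,\frac E{mt}\le\sigma_t(A)+\frac\kappa6 ,
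\]
while $\mu(A'\cup F)\ge\alpha-\kappa/6$. By Proposition~\ref{prop:compact}, some character maps $A'\cup F$ into an arc of length $(1-\kappa)/2$. This character is a candidate, which contradicts the choice of $F$. The claim is proved.

Now take an elementary approximation $B$ of $A_1$ with $\sigma_t(B)\le\sigma_t(A)+t$. Choose it so close to $A_1$ that the character of the claim factors through the torus and maps $B$ into an arc of length less than $1/2$. For large $p$, the set $B_p$ then lies in a progression with fewer than $p/2$ terms, so we may regard it as a set of integers. By equidistribution,
\[
 |B_p|\ge(\alpha_1-t)p,\qquad
 \frac1{tp}\sum_x\min\{1_{B_p}*1_{B_p}(x),\,tp\}\le(\sigma_t(A)+2t)p .
\]

In both cases $\sigma_t(A)\le3\alpha_1-46t$, so Theorem~\ref{thm:Z} applies with threshold $tp$. All but at most $10tp$ elements of $B_p$ therefore lie in a progression with at most $\ell p$ terms, where
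\[
 \ell=\sigma_t(A)-\alpha_1+25t .
\]
We have $\ell\le(1-\kappa)/2$ in case (a). In case (b) we have $\ell\le1/3$ and $\alpha_1>30t$. So Lemma~\ref{lem:transfer} applies with $\theta=10t$. It gives a nontrivial character $\chi$ of $G$ and an arc $I$ with
\[
 \mu\bigl(A\setminus\chi^{-1}(I)\bigr)\le(m+10)t,\qquad \mu(I)\le\sigma_t(A)-\alpha+(m+25)t .
\]
Since $G$ is connected, $\chi$ is surjective.
\end{proof}

\end{document}
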